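\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\newcommand\N{\mathbb{N}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\cP{\mathcal{P}}
\newcommand\cB{\mathcal{B}}
\newcommand\Qb{\overline{\Q}}
\newcommand\SO{\mathrm{SO}}

\begin{document}
\title{Algebraic rotations, hyperbolicity, and monochromatic squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every colouring of $\R^3$ with two colours contains a monochromatic unit square.
This determines the least dimension with this property, a problem going back to Erd\H{o}s, Graham,
Montgomery, Rothschild, Spencer and Straus. A higher-rank action on a solenoid reduces the problem
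to measurable colourings, and these are excluded by a computation with spherical harmonics.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we lower the dimension in the following theorem of K.~Cantwell \cite{Can}:

\begin{thm}\label{th:cantwell}
Every colouring of $\R^4$ with two colours contains a monochromatic unit square.\footnote{By a
{\it unit square} we mean the set of four vertices of a planar square with side one.}
\end{thm}

The problem originates in the 1973 paper of Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and
Straus \cite{EGMRSS}, where the statement is proved for $\R^6$. It is false in the plane, as one
sees by colouring half-open strips of width one alternately. To our knowledge, dimension three has
remained undecided. We settle this last case:

\begin{thm}\label{thm:main}
Every colouring of $\R^3$ with two colours contains a monochromatic unit square.
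\end{thm}

The colour classes are arbitrary sets. By compactness, it follows that some finite subset of $\R^3$
already has this property, although our proof does not exhibit one.

Earlier, G.~T\'oth \cite{Toth} treated all rectangles in $\R^5$, and K.~Moore and A.~Sagdeev
\cite{MS} found monochromatic unit rhombuses of unspecified shape in the plane; see
\cite[\S6.3]{BMP} for a survey of the area. The passage from arbitrary to measurable colourings
through invariant measures on a character group is due to OpenAI \cite{OAI}, for the unit distance
in the plane. M.~Koshelev, A.~Kupavskii and V.~Voronov \cite{KKV} carried it over to $\R^3$; see
also J.~Davies \cite{Dav} for related work. These transfers concern pairs of points. A square also
involves correlations of three and four points, and the measurable problem has to be solved as well.

The dynamical part of our proof parallels the scheme by which A.~Gorodnik and S.~Kadyrov \cite{GK} prove density
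modulo one. Algebraic numbers act on a compact abelian group, the expanded directions are separated
from the others, and long line segments in an expanded direction are projected to the circle.
In Section \ref{sec:setting} we set up such a group $\Omega$ for the rational rotations of the plane.
In Section \ref{sec:mass} we show that an invariant measure which avoids the non-expanded directions
is spread out along a $5$-adic direction, and in Section \ref{sec:segments} we use long $5$-adic
segments to deduce that its projection to the circle has mean zero. This gives a short new proof of
the rigidity theorem of \cite{OAI}, so that our argument does not depend on that paper.
In Section \ref{sec:measurable} we turn a counterexample to Theorem \ref{thm:main} into a measurable
one. In Section \ref{sec:proof} we obtain a contradiction from the spheres of radii $1$ and $\sqrt2$
around a point where the colour changes.

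\section{Setting}\label{sec:setting}

This section states the rigidity theorem that we need and reduces it to a statement about a solenoid.

Let $F$ be the field of real algebraic numbers. We regard $F^d$ as a discrete group. Its positive
definite functions are the Fourier transforms $\hat\mu(z)=\int\chi(z)\,d\mu(\chi)$ of finite positive
measures $\mu$ on the compact dual group. A character is called {\it tame} if it is continuous in the
Euclidean topology. The tame characters form a $\sigma$-compact subgroup. The function
$$
\|z\|_\mu:=\left(\int|\chi(z)-1|^2\,d\mu(\chi)\right)^{1/2}
=\big(2\hat\mu(0)-2\,\mathrm{Re}\,\hat\mu(z)\big)^{1/2}
$$
is subadditive. If it tends to zero as $z\to0$, then $\hat\mu$ is uniformly continuous and extends
to $\R^d$. Hence, by Bochner's theorem and dominated convergence, $\hat\mu$ is continuous at zero
if and only if $\mu$ is carried by the tame characters.

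We identify $F^2$ with $\Qb\subset\mathbb{C}$, on which the group $U=\{u\in\Qb:\,|u|=1\}$ acts by
rotations. The following statement is \cite[Theorem~2.3]{OAI}, where it is proved with the
Furstenberg--Zimmer structure theory.

\begin{thm}\label{thm:rigid}
Let $\mu$ be a finite $U$-invariant measure on the dual group of $\Qb$ which gives no mass to the
tame characters. Then $\hat\mu(z)=0$ for all $z\ne0$.
\end{thm}

Let $K=\Q(i)$, let $\A$ be its ring of adeles, and let
$$
\Omega:=\A/K,\qquad \Sigma:=U\cap K.
$$
We write $\pi:\A\to\Omega$ for the quotient map and $\psi$ for the standard character of the compact
group $\Omega$. It plays the role of the projection to the circle. The pairing $(x,k)\mapsto\psi(kx)$
identifies $\Omega$ with the dual group of $K$ (see \cite[Ch.~IV]{Weil}).

Let $\cP$ be a set of representatives, up to units, of the Gaussian primes lying over rational
primes congruent to $1$ modulo $4$. For $p\in\cP$, the element
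$$
u_p:=\bar p/p\in\Sigma
$$
expands the completion $K_p$, contracts $K_{\bar p}$, and is an isometry at all other places.
The directions which are not expanded by $\Sigma$ form the space
$$
V^0:=\{x\in\A:\, x_p=0\hbox{ for all }p\in\cP\}.
$$
Its image $L:=\pi(V^0)$ is a $\sigma$-compact $K$-subspace of $\Omega$.
In the next two sections we prove

\begin{prop}\label{prop:solenoid}
If $\mu$ is a finite $\Sigma$-invariant measure on $\Omega$ with $\mu(L)=0$, then $\int\psi\,d\mu=0$.
\end{prop}

For a character $\chi$ of $\Qb$ and $z\in\Qb$, let $\chi_z\in\Omega$ be the character
$k\mapsto\chi(kz)$ of $K$. The map $z\mapsto\chi_z$ is $K$-linear, so that
$V_\chi:=\{z:\,\chi_z\in L\}$ is a $K$-subspace of $\Qb$.

\begin{lem}\label{lem:dichotomy}
If $\mu$ is a finite $U$-invariant measure, then for $\mu$-almost every $\chi$ the space $V_\chi$ is
either $0$ or $\Qb$.
\end{lem}

\begin{proof}
Fix $z\ne0$ and $\theta\in F$. Let $M=K(\theta)$, $d=[M:K]$, and
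$$
w_n=\frac{\theta+n+i}{\theta+n-i}=1+\frac{2i}{\theta+n-i}\in U\cap M,\qquad n\in\N.
$$
Any $d$ of the numbers $(\theta+n-i)^{-1}$ are linearly independent over $K$, because a relation
would give a nonzero polynomial of degree less than $d$ vanishing at $\theta$. For $n\ne m$, the
difference $w_n-w_m$ is a nonzero $K$-multiple of $(\theta+n-i)^{-1}(\theta+m-i)^{-1}$.
Hence, any $d+1$ of the numbers $w_n$ span $M$, and every $\chi$ belongs to at most $d$ of the sets
$$
\{\chi:\, zw_n\in V_\chi,\ zM\not\subset V_\chi\},\qquad n\in\N.
$$
By invariance, all of them have the same measure as $\{\chi:\,z\in V_\chi,\ zM\not\subset V_\chi\}$,
so that this measure is zero. There are countably many pairs $(z,\theta)$, and the fields $M$
exhaust $\Qb$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}, assuming Proposition~\ref{prop:solenoid}]
Let $\mu'$ be the restriction of $\mu$ to the invariant set $\{V_\chi=\Qb\}$, and let
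$k_n=n!/5^{n^2}$. For $x\in V^0$ we have $k_nx\to0$ in $\A$. Therefore $\chi(k_n)\to1$ for
$\mu'$-almost every $\chi$, and $\|k_n\|_{\mu'}\to0$. Every $z\in\Qb$ with $|z|\le2k_n$ is a sum of
two elements of $k_nU$, whence $\|z\|_{\mu'}\le2\|k_n\|_{\mu'}$. This shows that $\mu'$ is carried by
the tame characters, and so $\mu'=0$. By Lemma \ref{lem:dichotomy}, $V_\chi=0$ almost everywhere.
Thus, for $z\ne0$, Proposition \ref{prop:solenoid} applies to the image of $\mu$ under
$\chi\mapsto\chi_z$, and it gives $\hat\mu(z)=0$.
\end{proof}

\section{Mass of small neighbourhoods}\label{sec:mass}

Let $D$ be the set of adeles $x$ which are integral at all finite places and satisfy
$|x_\infty|\le1/3$. We say that a Gaussian integer divides $x\in D$ if it does so at every finite
place. We fix $q\in\cP$ lying over $5$, identify $K_q$ with $\Q_5$, and put
$$
D_n:=\{x\in D:\, x_q\in5^n\Z_5\}.
$$
Here we establish the following estimate:

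\begin{prop}\label{prop:mass}
If $\nu$ is a $\Sigma$-invariant probability measure on $\Omega$ with $\nu(L)=0$, then
$\nu(\pi(D_n))=O(2^{-n/2})$.
\end{prop}

We bound the mass of a set by finding many disjoint translates of it, as in \cite{BL,EF}. Let
$$
\cP_j:=\{p\in\cP:\,2^j<|p|\le2^{j+1}\}.
$$
By the prime number theorem for progressions, $|\cP_j|\ge2^j$ for large $j$. Let $Y_j$ be the set of
$x\in D$ divisible by at least three quarters of the primes in $\cP_j$.

\begin{lem}\label{lem:disjoint}
Let $Y\subset D$ be a Borel set in which any two elements have a common divisor $m\in\Z[i]$ with
$|m|\ge4^{j+1}$. Then $\nu(\pi(Y\setminus Y_j))\le4/|\cP_j|$.
\end{lem}

\begin{proof}
Let $Y(p)=\{x\in Y:\,p\nmid x\}$. We claim that the sets $u_p\pi(Y(p))$, $p\in\cP_j$, are disjoint.
Suppose that $u_px-u_{p'}x'=k\in K$, where $p\ne p'$, $x\in Y(p)$ and $x'\in Y(p')$, and let $m$ be
the common divisor of $x$ and $x'$. Then $pp'k$ is a Gaussian integer divisible by $m$, and
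$|pp'k|\le\frac23\cdot4^{j+1}<|m|$. Hence $k=0$. This is impossible, since $u_{p'}x'$ is integral
at $p$ and $u_px$ is not.

By invariance, $\sum_{p\in\cP_j}\nu(\pi(Y(p)))\le1$. It remains to note that every element of
$Y\setminus Y_j$ lies in at least a quarter of the sets $Y(p)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
Let $Z$ be the set of $x\in\A$ such that, for all large $j$, we have $|x_p|_p<1$ for at least three
quarters of $p\in\cP_j$. This Borel set is $\Sigma$-invariant. The map $\pi$ is injective on $Z$,
because an element of $K$ with positive valuation at infinitely many primes is zero. Hence, the
restriction of $\nu$ to $\pi(Z)$ lifts to a finite invariant measure on $\A$. Since $u_p$ multiplies
$|x_p|_p$ by a constant greater than one, Poincar\'e recurrence shows that this lift is carried by
$V^0$. Therefore $\nu(\pi(Z))=0$.

Now let $n$ be large and $j_0=\lfloor n/2\rfloor-1$. Since $|q^n|=5^{n/2}\ge4^{j_0+1}$,
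Lemma \ref{lem:disjoint} applies to $Y=D_n$ with $j=j_0$. It also applies to $Y=Y_{j-1}$ for every
$j>j_0$, because two elements of $Y_{j-1}$ share at least half of the primes of $\cP_{j-1}$ as
divisors. From the inclusion
$$
D_n\setminus Z\subset(D_n\setminus Y_{j_0})\cup\bigcup_{j>j_0}(Y_{j-1}\setminus Y_j),
$$
we obtain $\nu(\pi(D_n))\le4\sum_{j\ge j_0}2^{-j}$, as required.
\end{proof}

\section{Projections of long line segments}\label{sec:segments}

Now we prove Proposition \ref{prop:solenoid}. The argument uses two elements of $\Sigma$,
$$
A:=u_q\quad\hbox{and}\quad B:=\frac{3+2i}{3-2i}.
$$
The first one stretches the line $\Q_5=K_q$ by the factor $5$ and expands no other direction.
The second one acts on this line isometrically. A {\it segment} of length $5^k$ is a set of the form
$x+\pi(5^{-k}\Z_5)$ with $x\in\Omega$. It consists of $5^k$ cosets of $\pi(\Z_5)$.

The next lemma says that only boundedly many of these cosets can have $B$-orbits with a biased
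projection to the circle. Second moment estimates of this kind go back to Host \cite{Host}; see also
\cite{BLMV}. Let $N_k$ be the order of $B$ modulo $5^k\Z_5$. For a finite nonempty set
$\Theta\subset\Sigma$ of elements integral at $q$, we put
$$
\Phi_k(x):=\frac1{|\Theta|N_k}\sum_{u\in\Theta}\sum_{j=0}^{N_k-1}\psi(uB^jx).
$$
This function is continuous and invariant under translations by $\pi(\Z_5)$.

\begin{lem}\label{lem:segments}
For every $\delta>0$ there is $C=C(\Theta,\delta)\ge1$, independent of $k$, such that the set
$\{|\Phi_k|\ge\delta\}$ meets every segment of length $5^k$ in at most $C$ cosets of $\pi(\Z_5)$.
\end{lem}

\begin{proof}
The $5$-adic unit $B$ is not a root of unity, and $|B^{4n}-1|_5=|n|_5\,|B^4-1|_5$.
Hence $N_k\ge c\,5^k$ for some $c>0$. The character $y\mapsto\psi(\pi(zy))$ is trivial on
$5^{-k}\Z_5$ exactly when $z\in5^k\Z_5$. Let $u\in\Theta$ and $|u|_5=5^{-m}$. The powers $B^j$,
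$0\le j<N_k$, are distinct modulo $5^k$, so that for each $j$ there are at most $5^m$ indices $j'$
with $u(B^j-B^{j'})\in5^k\Z_5$. By orthogonality,
$$
\sum_{y\in5^{-k}\Z_5/\Z_5}\Big|\frac1{N_k}\sum_{j=0}^{N_k-1}\psi\big(uB^j(x+\pi(y))\big)\Big|^2
\le\frac{5^{k+m}}{N_k}\le\frac{5^m}{c}.
$$
Averaging over $u$, we see that $\sum_y|\Phi_k(x+\pi(y))|^2$ is bounded in terms of $\Theta$ only.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:solenoid}]
By ergodic decomposition, we may assume that $\mu$ is an ergodic probability measure.
Let $\nu$ be the image of $\mu\times\mu$ under $(x,x')\mapsto x-x'$.
A coset $x+L$ of positive $\mu$-measure has a finite $\Sigma$-orbit. Then $(u-1)x\in L$ for some
$u\ne1$, and so $x\in L$. Thus all cosets of $L$ are $\mu$-null, $\nu(L)=0$, and
Proposition \ref{prop:mass} applies to $\nu$.

Suppose that $\alpha:=\int\psi\,d\mu\ne0$, and let $\epsilon>0$. By the mean ergodic theorem, there
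is a finite set $\Theta\subset\Sigma$ such that the average of the functions $\psi(ux)$,
$u\in\Theta$, is within $\sqrt\epsilon\,|\alpha|/2$ of $\alpha$ in $L^2(\mu)$. After multiplying
$\Theta$ by a power of $A^{-1}$, we may assume that its elements are integral at $q$. The same
$L^2$-bound holds for every $\Phi_k$. Hence, if we fix $k$ and set
$$
G_0=\{|\Phi_k|\ge|\alpha|/2\},\qquad G=\{|\Phi_k|\ge|\alpha|/4\},
$$
then $\mu(G_0)\ge1-\epsilon$. Let $C=C(\Theta,|\alpha|/4)$. We choose a neighbourhood $W$ of zero
in $\A$, which is a product of closed balls centred at zero and has $q$-component $\Z_5$, such that
$$
W-W\subset D\quad\hbox{and}\quad G_0+\pi(W-W)\subset G.
$$
We cover $\Omega$ by finitely many, say $M$, translates of $\pi(W)$.

Let $X_n$ be the set of $x$ such that $A^{jk}x\in G_0$ for all but at most $2\epsilon n$ of the
indices $j=1,\ldots,n$. By Markov's inequality, $\mu(X_n)\ge1/2$. We divide $X_n$ into at most $2^nM$
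parts, according to the set $J$ of indices with $A^{jk}x\in G_0$ and to a translate $x_0+\pi(W)$
containing $x$. We write the points of one part as $x_0+\pi(w)$, $w\in W$, and count the residues of
$w_q$ modulo $5^{nk}$.

Let $x,x'$ be two such points with $w_q\equiv w'_q$ modulo $5^{(j-1)k}$, where $j\in J$. Then
$A^{jk}(w'-w)=y+w''$, where $y\in5^{-k}\Z_5$ is the $q$-component and $w''\in W-W$. Hence
$$
A^{jk}x+\pi(y)=A^{jk}x'-\pi(w'')\in G.
$$
By Lemma \ref{lem:segments}, for fixed $x$ there are at most $C$ possibilities for $y$ modulo $\Z_5$,
that is, for $w'_q$ modulo $5^{jk}$. For $j\notin J$ we use the trivial bound $5^k$.
Altogether there are at most $C^n5^{2\epsilon nk}$ residues.

It follows that $X_n$ is covered by at most $M(2C)^n5^{2\epsilon nk}$ disjoint Borel sets whose
difference sets lie in $\pi(D_{nk})$. By the Cauchy--Schwarz inequality,
$$
\nu(\pi(D_{nk}))\ge\frac1{4M}(2C)^{-n}5^{-2\epsilon nk}.
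$$
As $n\to\infty$, Proposition \ref{prop:mass} gives $(2C)^{1/k}5^{2\epsilon}\ge\sqrt2$.
Since $C$ does not depend on $k$, this fails for $\epsilon=1/20$ and large $k$.
\end{proof}

\section{Existence of measurable colourings}\label{sec:measurable}

From now on the colours are $1$ and $-1$, and we suppose that Theorem \ref{thm:main} is false.
In this section we deduce

\begin{prop}\label{prop:measurable}
There is a Borel function $f:\R^3\to\{\pm1\}$ such that for every unit square $Q$ and almost every
$(x,\gamma)\in\R^3\times\SO(3)$, the function $f$ is not constant on $x+\gamma Q$.
\end{prop}

Let $X$ be the nonempty compact space of colourings $c:F^3\to\{\pm1\}$ without monochromatic unit
squares, and let $c_x$ be the function $c\mapsto c(x)$ on $X$. If $c_1,\ldots,c_4$ are the colours of
the vertices of a unit square, then $\prod(1+c_i)=\prod(1-c_i)=0$. Equivalently,
\begin{align}
\sum_ic_i+\sum_{i<j<l}c_ic_jc_l&=0,\label{eq:odd}\\
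1+\sum_{i<j}c_ic_j+c_1c_2c_3c_4&=0.\label{eq:even}
\end{align}

The rotation group of $F^3$ is not amenable, so we average about one axis at a time.
For $j=1,2$, we fix an invariant mean on the abelian group $\Lambda_j$ of rotations of $F^3$ about the
$j$th coordinate axis. For a bounded function $\phi$ on $F^3$, let $M_j\phi(x)$ be the mean of
$\gamma\mapsto\phi(\gamma x)$. The operators $M_j$ preserve positive definiteness.

\begin{lem}\label{lem:three}
If $\phi$ is positive definite on $F^3$, then $M_1M_2M_1\phi$ is the sum of a uniformly continuous
function and a multiple of the indicator function of $\{0\}$.
\end{lem}

\begin{proof}
Let $\hat\mu$ be a $\Lambda_j$-invariant positive definite function, and let $\mu'$ be the restriction
of $\mu$ to the characters that are not tame on the plane $e_j^\perp$. By Theorem \ref{thm:rigid},
$\hat\mu'$ vanishes on $e_j^\perp\setminus\{0\}$. If $x$ is not on the $j$th axis, then the functions
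$\chi\mapsto\chi(\gamma x)$, $\gamma\in\Lambda_j$, are therefore orthogonal in $L^2(\mu')$. They all have
the integral $\hat\mu'(x)$, which must be zero by Bessel's inequality. Thus $\hat\mu$ is a sum of two
positive definite functions, the first supported on the $j$th axis and the second continuous on
$e_j^\perp$.

We decompose in this way $M_1\phi=\phi_1+\phi_2$ and $M_2\phi_2=\phi_3+\phi_4$. Since finite subsets of
$\Lambda_j$ have mean zero, $M_2\phi_1$ and $M_1\phi_3$ are supported at the origin. On the second
axis, $M_2\phi_2$ agrees with $\phi_2$ and is continuous. Hence the measure of $M_2\phi_2$, and with it
the measure of $\phi_4$, is carried by characters that are tame on this axis. The latter measure is
also carried by characters that are tame on $e_2^\perp$. Therefore $\phi_4$ is continuous on $F^3$.
Then $M_1\phi_4$ is positive definite and continuous at zero, and the lemma follows.
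\end{proof}

We take a translation-invariant probability measure on $X$ and average it successively over
$\Lambda_1$, $\Lambda_2$ and $\Lambda_1$, by applying the means to integrals of continuous functions.
The result is a translation-invariant probability measure $\PP$, and by Lemma \ref{lem:three},
$$
\E[c_xc_y]=\phi(x-y)\quad\hbox{for $x\ne y$},
$$
where $\phi$ is uniformly continuous. Let $T_x$, $x\in F^3$, be the translation operators on $L^2(\PP)$,
so that $T_xc_y=c_{x+y}$. Let $f_0$ be a weak limit of $c_{x_n}$ along a sequence of distinct points
$x_n\to0$, and put
$$
f_x:=T_xf_0,\qquad \eta_x:=c_x-f_x.
$$
Then $|f_x|\le1$ and $\E[f_xc_y]=\E[f_xf_y]=\phi(x-y)$ for all $x,y$. Hence the functions $\eta_x$ are
pairwise orthogonal, and $x\mapsto f_x$ extends to a uniformly continuous map $\R^3\to L^2(\PP)$.
Let $\cB$ be the $\sigma$-algebra generated by the functions $f_x$.

\begin{lem}\label{lem:decor}
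Let $w\in L^\infty(\cB)$.
\begin{enumerate}
\item[(i)] Let $\varphi\in L^\infty(\PP)$ and $R,\epsilon>0$. Then for all but finitely many $z\in F^3$,
we have $|\E[w\,T_x(\varphi\eta_z)]|<\epsilon$ for every $x\in F^3$ with $|x|\le R$.
\item[(ii)] $\E[wc_x]=\E[wf_x]$ for all $x\in F^3$.
\item[(iii)] If $x_n,y_n\in F^3$ converge to $x,y\in\R^3$ and the vectors $y_n-x_n$ are distinct, then
$\E[wc_{x_n}c_{y_n}]\to\E[wf_xf_y]$.
\end{enumerate}
\end{lem}

\begin{proof}
Approximating $w$ by polynomials in the functions $f_y$, we see that $x\mapsto T_xw$ is uniformly
continuous in $L^2(\PP)$. Hence the set $\{\varphi\,T_{-x}w:\,|x|\le R\}$ is precompact.
Since $\E[w\,T_x(\varphi\eta_z)]=\langle\varphi\,T_{-x}w,\eta_z\rangle$, Bessel's inequality gives (i).
Writing $\eta_x=T_{x-z}\eta_z$ with $z$ in an infinite bounded set, we obtain (ii) from (i) with
$\varphi=1$. For (iii), we replace $c_{y_n}$ by $f_{y_n}$ using (i) with $\varphi=c_0$, and then
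$c_{x_n}$ by $f_{x_n}$ using (ii).
\end{proof}

We fix a unit square $Q=\{x_1,\ldots,x_4\}$ in $\R^3$. Relation \eqref{eq:odd} passes to the
functions $f_x$:

\begin{lem}\label{lem:odd}
Almost surely, $\prod_i(1+f_{x_i})=\prod_i(1-f_{x_i})$.
\end{lem}

\begin{proof}
Let $w\in L^\infty(\cB)$. We approximate $Q$ by unit squares
$$
Q_n=\{y_n,\ y_n+u_n,\ y_n+v_n,\ y_n+u_n+v_n\}\subset F^3
$$
with distinct vectors $u_n$. Any three vertices of $Q_n$ have the form $y,\,y+u_n,\,y+z$, where
$z\in\{\pm v_n,u_n\pm v_n\}$. Once $u_n$ is chosen, there remain infinitely many admissible choices
of $v_n$. By Lemma \ref{lem:decor}(i) with $\varphi=c_0c_{u_n}$, we can choose $v_n$ so that
$$
|\E[wc_yc_{y+u_n}\eta_{y+z}]|<1/n
$$
for each of the four triples. Thus $c_{y+z}$ may be replaced by $f_{y+z}$, which converges in
$L^2(\PP)$ to some $f_{x_l}$. By Lemma \ref{lem:decor}(iii) with the weight $wf_{x_l}$, the expectation
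$\E[wc_yc_{y+u_n}c_{y+z}]$ converges to the corresponding $\E[wf_{x_i}f_{x_j}f_{x_l}]$.
Now \eqref{eq:odd} for $Q_n$ and Lemma \ref{lem:decor}(ii) give
$$
\E\Big[w\Big(\sum_if_{x_i}+\sum_{i<j<l}f_{x_i}f_{x_j}f_{x_l}\Big)\Big]=0.
$$
Since $w$ is arbitrary, the lemma follows.
\end{proof}

Lemma \ref{lem:odd} shows that the four values $f_{x_i}$ can be all nonnegative, or all nonpositive,
only if they all vanish. We exclude this possibility by a parity argument.

\begin{lem}\label{lem:parity}
There is $N\in\N$ such that for every $\delta>0$ one can find $N$ unit squares in $F^3$, each within
$\delta$ of $Q$, whose sum modulo $2$ consists of two distinct points within $\delta$ of $x_1$.
\end{lem}

\begin{proof}
We work in the group ring $\mathbb{F}_2[F^3]$, write $t^x$ for the element given by $x$, and put
$[x;a,b]=t^x(1+t^a)(1+t^b)$. Let $a\ne0$, let $b\perp a$ be a unit vector, and let $d\perp a$ be small.
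In the plane $a^\perp$ we write
$$
(2-|d|)b+d=b_1+b_3,\qquad(2-|d|)b=b_2+b_4
$$
with unit vectors $b_j\in F^3$. They tend to $b$ as $d\to0$, and $d=(b_1-b_2)+(b_3-b_4)$. Hence
\begin{equation}\label{eq:four}
[x;a,d]=[x;a,b_1]+[x';a,b_2]+[x';a,b_3]+[x+d;a,b_4],
\end{equation}
where $x'=x+b_1-b_2$.

Let $[x;u,v]$ be a unit square in $F^3$ close to $Q$, with $x$ close to $x_1$, and let $d\perp d'$ be
small nonzero vectors in $u^\perp$. By \eqref{eq:four} with $a=d$ and $b=u$, the rectangle $[x;d,d']$ is
a sum of four rectangles with sides $d$ and $u_j$, where $u_j$ is a unit vector close to $u$.
To each of them we apply \eqref{eq:four} with $a=u_j$ and with $b\perp u_j$ close to $v$.
This expresses $[x;d,d']$ as a sum of sixteen unit squares close to $Q$.

Finally, take $|d|=|d'|$ and put $Y=t^d$, $Z=t^{d'}$. In characteristic two,
\begin{align*}
1+Y^4={}&(1+Y^2)\cdot(1+YZ)(Y+Z)\\
&+(1+Y)(1+Y+Y^2+YZ)\cdot(1+Y)(1+Z).
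\end{align*}
Here $(1+Y)(1+Z)$ is a square with sides $d,d'$, and $(1+YZ)(Y+Z)$ is a square with sides $d\pm d'$.
Thus $t^x+t^{x+4d}$ is a sum of ten small squares near $x$ parallel to $u^\perp$, and the lemma holds
with $N=160$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measurable}]
Let $w$ be the indicator function of the event $S=\{f_{x_1}=\cdots=f_{x_4}=0\}$. We apply
Lemma \ref{lem:parity} with $\delta\to0$ and obtain squares $Q_n^1,\ldots,Q_n^N$ with sum
$\{y_n,y_n'\}$. After moving the $n$th configuration by a suitable small rotation of $F^3$, we may
assume that no nonzero difference of its points occurs in an earlier configuration.
By \eqref{eq:even} and Lemma \ref{lem:decor}(iii),
$$
\E\Big[w\Big(1+\prod_{x\in Q_n^m}c_x\Big)\Big]\to-\sum_{i<j}\E[wf_{x_i}f_{x_j}]=0,\qquad 1\le m\le N.
$$
Hence, on $S$, each of these $N$ products converges to $-1$ in probability. Multiplying them, we get
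$\E[wc_{y_n}c_{y'_n}]\to(-1)^N\PP(S)$. By Lemma \ref{lem:decor}(iii), the same limit equals
$\E[wf_{x_1}^2]=0$. Therefore $\PP(S)=0$.

Since $x\mapsto f_x$ is continuous in $L^2(\PP)$, it has a jointly measurable version on $\R^3\times X$.
We give $x$ the colour $1$ if $f_x\ge0$, and the colour $-1$ otherwise. By Lemma \ref{lem:odd} and
the previous paragraph, each unit square is monochromatic with probability zero. By Fubini's theorem,
almost every one of these colourings has the required property.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $f$ be the colouring given by Proposition \ref{prop:measurable}. As in Falconer's work
\cite{Fal}, we look at it from a point where the colour changes. We use four kinds of unit squares,
each forming a single $\SO(3)$-orbit:
\begin{enumerate}
\item[(a)] $\{0,a,b,a+b\}$, where $a,b$ are orthonormal;
\item[(b)] the unit squares on the unit sphere $S^2$;
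\item[(c)] $\{a,b,a+n,b+n\}$, where $a,b,n\in S^2$, $|a-b|=1$ and $n\perp a,b$;
\item[(d)] the unit squares on the sphere $\sqrt2\,S^2$.
\end{enumerate}
Apart from the origin, all their vertices lie in $\mathcal{S}:=S^2\cup\sqrt2\,S^2$. We equip
$\mathcal{S}$ with the sum $\sigma$ of the two normalised surface measures.

\begin{lem}\label{lem:boundary}
There is a measurable colouring $\kappa:\mathcal{S}\to\{\pm1\}$ in which almost no square of type
{\rm(b)}, {\rm(c)} or {\rm(d)} is monochromatic, and almost no triple $\{a,b,a+b\}$ with orthonormal
$a,b$ is monochromatic.
\end{lem}

\begin{proof}
Call $x$ regular if $f$ is nonconstant on $x+Q$ for almost every square $Q$ of each of the four
types. Almost every $x$ is regular. Let $\tau_f(x)=f(x+\cdot)\in L^1(\sigma)$.

We fix a cube on which $f$ is not almost everywhere constant. By Fubini's theorem, there is a
coordinate direction such that $f$ is not almost everywhere constant on a set of positive measure
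of the segments crossing the cube in this direction. Let $H$ be a ball containing the
$2$-neighbourhood of the cube, and choose continuous functions $\varphi_n$ with
$\|f-\varphi_n\|_{L^2(H)}\le2^{-n}$. For $x$ in the cube,
$$
\|\tau_f(x)-\tau_{\varphi_n}(x)\|_{L^1(\sigma)}=m_n(x),\quad\hbox{where }
m_n=\sigma*(1_H|f-\varphi_n|).
$$
Since $\hat\sigma(\xi)=O((1+|\xi|)^{-1})$, the norm of $m_n$ in the Sobolev space $W^{1,2}(\R^3)$ is
$O(2^{-n})$. Hence $\sum_nn\,m_n$ belongs to this space and is essentially bounded on almost every
line in the chosen direction. On the corresponding segments, $\tau_{\varphi_n}\to\tau_f$ uniformly
outside a null set, so that $\tau_f$ agrees almost everywhere with a continuous map $\tau$.

Thus we can choose a segment and a subset of full measure in it, on which $f$ takes both values,
all points are regular, and $\tau_f=\tau$. Since the segment is connected, it has a point $x$ which
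is a limit of points of this subset of each colour. We put $\kappa=\tau(x)$. The conditions on squares
of types (b), (c), (d) are preserved by limits in $L^1(\sigma)$. By type (a), the approximating points
of colour $1$ show that almost no triple $\{a,b,a+b\}$ has colour $1$, and the points of colour $-1$
do the same for the other colour.
\end{proof}

We define functions on $S^2$ by $g(a)=\kappa(a)$ and $h(a)=\kappa(\sqrt2\,a)$. For unit vectors $a,b$
with $a\cdot b=t$, we write
$$
\langle g,h\rangle_t:=\int_{\SO(3)}g(\gamma a)h(\gamma b)\,d\gamma,
$$
and similarly for the pairs $g,g$ and $h,h$. We derive four relations between these correlations.
In each case we consider a generic rotation of a fixed configuration and then integrate over $\SO(3)$.

If three signs are not all equal, then the sum of their pairwise products is $-1$. Applying this to
$\{a,b,a+b\}$, we obtain
\begin{equation}\label{eq:r1}
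1+\langle g,g\rangle_0+2\langle g,h\rangle_{1/\sqrt2}=0.
\end{equation}

Next, consider a regular octahedron with unit edges and pairs of opposite vertices $\{0,z\}$,
$\{a,a'\}$, $\{b,b'\}$. Since $a\perp a'$ and $a+a'=z$, the sum $\kappa(a)+\kappa(a')$ is either $0$ or
$-2\kappa(z)$. The same holds for $\kappa(b)+\kappa(b')$. If both sums were nonzero, the square
$\{a,b,a',b'\}$ of type (b) would be monochromatic. Hence their product vanishes, and
\begin{equation}\label{eq:r2}
\langle g,g\rangle_{1/2}=0.
\end{equation}

Similarly, let $a,b,n$ be as in (c). Each of the sums $\kappa(a)+\kappa(a+n)$ and
$\kappa(b)+\kappa(b+n)$ is either $0$ or $-2\kappa(n)$, and they cannot both be nonzero.
Expanding their product, we obtain
\begin{equation}\label{eq:r3}
\langle g,g\rangle_{1/2}+2\langle g,h\rangle_{1/\sqrt8}+\langle h,h\rangle_{3/4}=0.
\end{equation}

Finally, the sum of the colours of a square of type (d) is at most $2$ in absolute value.
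Squaring this sum gives
\begin{equation}\label{eq:r4}
2\langle h,h\rangle_{3/4}+\langle h,h\rangle_{1/2}\le0.
\end{equation}

We show that these relations are incompatible, using a matrix version of the method of Delsarte,
Goethals and Seidel \cite{DGS}. Let $g_\ell,h_\ell$ be the components of $g,h$ in the space of
spherical harmonics of degree $\ell$, and let $P_\ell$ be the Legendre polynomial. By the Funk--Hecke
formula,
$$
\langle g,h\rangle_t=\sum_{\ell\ge0}P_\ell(t)\langle g_\ell,h_\ell\rangle.
$$
We add \eqref{eq:r1}--\eqref{eq:r4} with the weights $1,\frac14,\frac14,\frac1{12}$, and write the
constant in \eqref{eq:r1} as $1=\frac58\|g\|^2+\frac38\|h\|^2$. This yields
\begin{equation}\label{eq:form}
\sum_{\ell\ge0}\Big(a_\ell\|g_\ell\|^2+2b_\ell\langle g_\ell,h_\ell\rangle+d_\ell\|h_\ell\|^2\Big)\le0,
\end{equation}
where
\begin{align*}
a_\ell&=\tfrac58+P_\ell(0)+\tfrac12P_\ell(\tfrac12),\\
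b_\ell&=P_\ell(\tfrac1{\sqrt2})+\tfrac14P_\ell(\tfrac1{\sqrt8}),\\
d_\ell&=\tfrac38+\tfrac5{12}P_\ell(\tfrac34)+\tfrac1{12}P_\ell(\tfrac12).
\end{align*}
We claim that
\begin{equation}\label{eq:pos}
a_\ell>0\quad\hbox{and}\quad a_\ell d_\ell>b_\ell^2\qquad\hbox{for all $\ell\ge0$.}
\end{equation}

For $\ell\le16$, the recurrence $(\ell+1)P_{\ell+1}(t)=(2\ell+1)tP_\ell(t)-\ell P_{\ell-1}(t)$ gives the
following values, in which $a_\ell$ and $d_\ell$ are rounded down and $|b_\ell|$ is rounded up.
$$
\begin{array}{r|ccc||r|ccc}
\ell&a_\ell&|b_\ell|&d_\ell&\ell&a_\ell&|b_\ell|&d_\ell\\ \hline
0&2.125&1.250&0.875& 9&0.491&0.267&0.481\\
1&0.875&0.796&0.729&10&0.284&0.166&0.469\\
2&0.062&0.172&0.507&11&0.656&0.053&0.420\\
3&0.406&0.282&0.309&12&0.967&0.258&0.351\\
4&0.855&0.413&0.205&13&0.707&0.295&0.289\\
5&0.669&0.296&0.208&14&0.386&0.125&0.266\\
6&0.474&0.092&0.284&15&0.519&0.124&0.299\\
7&0.736&0.097&0.379&16&0.746&0.264&0.376\\
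8&0.861&0.228&0.451&&&&
\end{array}
$$
The rounded values satisfy \eqref{eq:pos}. The closest cases are $\ell=1,2,4$, where $a_\ell d_\ell$
exceeds $0.637$, $0.031$, $0.175$, while $b_\ell^2$ is less than $0.634$, $0.030$, $0.171$ respectively.

For $\ell\ge17$, we use Bernstein's inequality \cite[Theorem~7.3.3]{Sz},
$$
|P_\ell(\cos\theta)|\le\left(\frac{2}{\pi\ell\sin\theta}\right)^{1/2},\qquad0<\theta<\pi.
$$
With $s=\ell^{-1/2}\le0.243$, it gives
$$
a_\ell\ge\tfrac58-1.227s>0.32,\quad d_\ell\ge\tfrac38-0.481s>0.25,\quad |b_\ell|\le1.156s<0.281.
$$
Hence $a_\ell d_\ell>0.08>b_\ell^2$, and \eqref{eq:pos} is proved.

By \eqref{eq:pos}, every term of \eqref{eq:form} is nonnegative, and it is positive unless
$g_\ell=h_\ell=0$. Since $\|g\|=1$, this is a contradiction, and Theorem \ref{thm:main} follows.
\qed

\end{document}
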